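\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\M{{\mathbb M}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\sF{{\mathscr F}}
\def\sG{{\mathscr G}}
\def\eps{\varepsilon}
\def\oB{\overline{B}}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}

\begin{document}

\title[Hausdorff measure of Brownian cut points]
{The exact Hausdorff measure of Brownian cut points and cut times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact Hausdorff measure functions for the cut points and the cut times of Brownian motion in
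$\R^d$, $d=2,3$. In terms of the intersection exponent $\xi$, they are
$r^{2-\xi}(\log\log(1/r))^{(d-2+\xi)/d}$ and $r^{1-\xi/2}(\log\log(1/r))^{\xi/2}$.
Both Hausdorff measures are deterministic multiples of the Minkowski content of the cut points.
We also find the order of the upper tail of the content, and characterize the content by locality and scaling.
The main estimate is a form of strong local nondeterminism for the cut set. It reduces moments of every
order to nearest-neighbor integrals, which we bound by the Voronoi method of Lee and Xiao.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the exact size, in the sense of Hausdorff measure, of the set of cut points of Brownian
motion and of the corresponding set of times.

Let $d\in\{2,3\}$ and let $\gamma:[a,b]\to\R^d$ be continuous. A \emph{loop} of $\gamma$ is a nonempty open
interval $(v,w)$ with $\gamma(v)=\gamma(w)$. The times that lie in no loop are the \emph{cut times}, and their
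images are the \emph{cut points}. They form the compact sets
\[
\cT(\gamma)=\{t\in[a,b]:\gamma[a,t)\cap\gamma(t,b]=\varnothing\},\qquad A(\gamma)=\gamma(\cT(\gamma)).
\]
Let $W$ be a standard Brownian motion in $\R^d$. For $\gamma=W|_{[0,1]}$ we write $\cT$ and $A$.
Two independent Brownian motions started at unit distance travel a distance $R$ without meeting with
probability of order $R^{-\xi}$, where $\xi$ is the intersection exponent. It equals $5/4$ for $d=2$ \cite{LSW}.
For $d=3$ it lies in $(1/2,1)$ and its value is unknown (see \cite{LV}). Put
\[
\alpha=2-\xi,\qquad \eta=d-\alpha=d-2+\xi .
\]

Burdzy \cite{B89} proved that Brownian motion has cut points other than its endpoints. Lawler \cite{L96}
proved in 1996 that $A$ and $\cT$ have Hausdorff dimensions $\alpha$ and $\alpha/2$. The finest result so far on
the size of $A$ is the existence of its Minkowski content, due to Holden, Lawler, Li and Sun
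\cite[Theorems 1.1 and 1.3]{HLLS}:
\begin{itemize}
\item[(M)] Almost surely, the measures $\mu^\eps(dx)=\eps^{-\eta}{\bf 1}\{\dist(x,A)\le\eps\}\,dx$ converge weakly
as $\eps\to0$ to a finite measure $\mu$ without atoms, and $\P\{\mu\ne0\}>0$.
\end{itemize}
(They work with the Brownian path measure from $0$ to a unit vector. Integrating its scaled and rotated copies
over the endpoint gives $\int_0^\infty\P\{W|_{[0,t]}\in\cdot\}\,dt$, so (M) follows by scaling.)
Gao, Li, Panov and Shiraishi \cite{GLPS} showed that the content is the scaling limit of the counting measure on
random walk cut points.

The exact Hausdorff measure function of the whole Brownian path has been known since the work of Ciesielski
and Taylor \cite{CT62,T64}. Sets defined by an avoidance condition are harder to treat, because distant parts of
the path interact. Schramm's question on the exact measure function of the SLE curve was answered only
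recently, in \cite{O26}, and Zhan \cite{Z26} identified the resulting measure with the natural length.
Those theorems concern planar curves, and we do not use them. To our knowledge, the corresponding problem for
$A$ and $\cT$ has remained open in both dimensions.

We solve this problem. For small $r>0$ let
\begin{equation}\label{gauges}
\varphi(r)=r^{\alpha}\big(\log\log(1/r)\big)^{\eta/d},\qquad
\psi(r)=r^{\alpha/2}\big(\log\log(1/r)\big)^{\xi/2}.
\end{equation}
Theorem \ref{T:main} states that almost surely
\[
0<\cH^\varphi(A)<\infty\quad\text{and}\quad 0<\cH^\psi(\cT)<\infty,
\]
and that both Hausdorff measures are deterministic multiples of $\mu$. In the plane, the two functions are
$r^{3/4}(\log\log(1/r))^{5/8}$ and $r^{3/8}(\log\log(1/r))^{5/8}$. In $\R^3$ the two powers of the iterated
logarithm are different.

Our starting point is the method of Lee and Xiao \cite{LX} for local times of Gaussian fields, which extends that
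of Xiao \cite{X97}. There, strong local nondeterminism bounds an $n$-point density by a product of powers of
nearest-neighbor distances. A Voronoi partition then integrates this product with the correct power of $n!$,
and that power becomes the exponent of the iterated logarithm. We prove a substitute for strong local
nondeterminism: given the path outside a ball of radius $R$, the concentric ball of radius $r$ contains a cut
point with probability at most $C(r/R)^\eta$, however many times the path enters the larger ball.
A geometric lemma turns this into a bound of the form
\begin{equation}\label{intro:npoint}
C^n\prod_{k=1}^n\Big[\min_{i<k}|z_k-z_i|\Big]^{-\eta}
\end{equation}
for the $n$-point function of $\mu$, to which the Voronoi estimate applies. Bounds of this shape, with unspecified
dependence of the constant on $n$, were obtained for SLE by Rezaei and Zhan \cite{RZ}. The use of disjoint
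annuli to derive them is familiar from critical percolation; see Kiss \cite{K14}.

For the upper bounds on the Hausdorff measures we follow the classical plan of \cite{T64}, and show that nearly
every cut point sees an unusually large mass at some small scale. We produce this mass by making the path follow
a self-avoiding curve that fills a cube. The construction works for every local measure on the cut set that
scales like $\mu$. This generality lets us identify the measures without any mixing estimate.

Section \ref{S:mom} proves \eqref{intro:npoint} and the moment estimates. Section \ref{S:Holder} deduces upper bounds
for the densities of the content in space and in time, and Section \ref{S:dense} proves the matching lower
bounds. Section \ref{S:exact} contains the main theorem, a uniqueness theorem, and the tail estimates.
Apart from standard facts about Brownian motion and Hausdorff measures, we use only (M) and three
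estimates of Lawler, stated below as (L1)--(L3).

The letters $c$ and $C$ stand for positive finite constants that may change from line to line.
Open and closed balls are written $B(z,r)$ and $\oB(z,r)$, and $\An(z,r,R)=\{x:r<|x-z|<R\}$.
We write $|S|$ for Lebesgue measure and $e_1$ for the first coordinate vector.

\section{Moment estimates for the Minkowski content}\label{S:mom}

Let $W^1,W^2$ be independent Brownian motions started in $\oB(0,1)$. Let $T^i_n$ be the first time at which
$|W^i|=e^n$, write $T_n=T_n^1$, and let $\sF_n$ be generated by the two paths up to these times. Define
\[
N_n=\{W^1[0,T^1_n]\cap W^2[0,T^2_n]=\varnothing\}.
\]
The following estimate is from \cite{L96}; see also \cite[Section 2.2]{LV}.
\begin{itemize}
\item[(L1)] $\P(N_n)\le Ce^{-\xi n}$ for all $n\ge0$, uniformly in the starting points.
\end{itemize}
We need three consequences.

\begin{lemma}\label{L:pair}
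Uniformly in the starting points and in the integers $0\le k\le n$:
\begin{enumerate}
\item[(i)] $\E[T_k;N_n]\le Ce^{2k}e^{-\xi n}$;
\item[(ii)] $\P\big(N_n,\ W^1[T_i,T_{i+1}]\cap\oB(0,e^k)\neq\varnothing\big)\le Ce^{-(i-k)/2}e^{-\xi n}$ for $k\le i<n$;
\item[(iii)] $\P\{W^1[0,T^1_n]\cap W^2[0,T^2_n]\subset\oB(0,1)\}\le Ce^{-\xi n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_{i,n}$ be the event that $W^1[T^1_i,T^1_n]$ and $W^2[T^2_i,T^2_n]$ are disjoint. By (L1) and scaling,
$\P(N_{i,n}\,|\,\sF_i)\le Ce^{-\xi(n-i)}$.

(i). Since $N_n\subset N_{i-1}\cap N_{i,n}$ and $\E[T_i-T_{i-1}\,|\,\sF_{i-1}]\le e^{2i}$, we have
$\E[T_i-T_{i-1};N_n]\le Ce^{2i}e^{-\xi n}$. Likewise $\E[T_0;N_n]\le Ce^{-\xi n}$. Now sum over $i\le k$.

(ii). Given $\sF_i$, the probability that after time $T_i$ the path $W^1$ reaches $\oB(0,e^k)$ without first
meeting $W^2[0,T^2_i]$ is at most $Ce^{-(i-k)/2}$. For $d=3$ this holds because the ball is hit at all with
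probability $e^{-(i-k)}$. For $d=2$ it is the Beurling estimate \cite[Theorem 3.76]{L05} after an inversion,
because $W^2[0,T_i^2]$ crosses $\An(0,e^k,e^i)$. Combine this with the bounds for $N_i$ and $N_{i+1,n}$.

(iii). Let $q_n$ be the supremum of this probability over the starting points, and suppose that the event occurs.
If neither path visits $\oB(0,1)$ between its hitting times of the radii $e$ and $e^n$, then $N_{1,n}$ occurs.
Otherwise, let $i<n$ be the largest integer such that one of the paths visits $\oB(0,1)$ between its hitting
times of $e^i$ and $e^{i+1}$. Then $N_{i+1,n}$ occurs, and the argument for (ii) applies to that visit. Hence
\[
q_n\le Ce^{-\xi n}+C\sum_{i=1}^{n-1}q_i\,e^{-i/2}e^{-\xi(n-i)}.
\]
The discrete Gronwall inequality gives $e^{\xi n}q_n\le C\prod_{i\ge1}(1+Ce^{-i/2})<\infty$.
\end{proof}

It is convenient to fix the endpoint of the path instead of its duration. Let $D=B(0,3)$, and let $G_U$ denote
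the Green function of a ball $U$. For $y\in D\setminus\{0\}$, let $\P_y$ be the law of Brownian motion from $0$
conditioned to end at $y$ before leaving $D$, that is, the Doob transform by $G_D(\cdot,y)$. We write
$\gamma:[0,\zeta]\to D$ for the path. For nonnegative functionals $F$,
\begin{equation}\label{disint}
\int_0^\infty\E\big[F(W|_{[0,t]});\,W[0,t]\subset D\big]\,dt=\int_DG_D(0,y)\,\E_y[F(\gamma)]\,dy .
\end{equation}

Suppose that $\oB(z,R)\subset D\setminus\{0,y\}$. The \emph{excursions} of $\gamma$ in $B(z,R)$ are the successive
pieces that start when $\gamma$ hits $\oB(z,R/2)$ and end when it next leaves $B(z,R)$. Let $\sG(z,R)$ be the
$\sigma$-algebra generated by the ordered list of the remaining pieces, each with its clock started at $0$.
It determines the number of excursions and their endpoints. By the strong Markov property, given $\sG(z,R)$ the
excursions are independent Brownian motions conditioned on their exit points. For $r<R$ let
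\[
E(z,r,R)=\big\{\exists\,t:\ \gamma(t)\in\oB(z,r)\text{ and }\gamma[0,t]\cap\gamma[t,\zeta]\cap\An(z,r,R)=\varnothing\big\}.
\]
This event occurs whenever $\oB(z,r)$ contains a cut point. Moreover,
\begin{equation}\label{meas}
E(z,r,R)\in\sG(z',R')\quad\text{if}\quad\oB(z',R')\cap\An(z,r,R)=\varnothing .
\end{equation}
Indeed, the excursions in $B(z',R')$ miss the annulus. If the time $t$ belongs to one of them, then
$\oB(z',R')\subset\oB(z,r)$, and $t$ may be replaced by the starting time of that excursion.

The next lemma takes the place of strong local nondeterminism.

\begin{lemma}\label{L:SLND}
There is $C=C(d)$ such that, whenever $r<R$ and $\oB(z,R)\subset D\setminus\{0,y\}$,
\[
\P_y\big(E(z,r,R)\,\big|\,\sG(z,R)\big)\le C(r/R)^\eta\quad\text{a.s.}
\]
\end{lemma}

\begin{proof}
Change coordinates so that $B(z,R)$ becomes $U=B(0,1)$, and write $\sG=\sG(0,1)$. We may assume $r<1/100$.
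Let $\Lambda$ be the Lebesgue measure of the set of $t$ such that
\begin{equation}\label{approxcut}
|\gamma(t)|\le2r\quad\text{and}\quad\gamma[0,t]\cap\gamma[t,\zeta]\cap\An(0,2r,1)=\varnothing .
\end{equation}
On $E(0,r,1)$, some excursion in $B(0,2r)$ consists entirely of such times. Whether a given excursion has
this property is determined by $\sG(0,2r)$, which contains $\sG$. Given $\sG(0,2r)$, each of these excursions has
mean duration at least $cr^2$, by Harnack's inequality. Therefore
\begin{equation}\label{PE}
\P_y(E(0,r,1)\,|\,\sG)\le Cr^{-2}\,\E_y[\Lambda\,|\,\sG].
\end{equation}

Condition on $\sG$. Let $\kappa\ge1$ be the number of excursions in $U$ (if there are none, then $\Lambda=0$), and
let $\Lambda_i$ be the contribution of the $i$th one. Say it runs from $a$ to $b$, where $|a|=1/2$ and $|b|=1$.
Split it at a time chosen according to Lebesgue measure. The position $x$ at that time has intensity
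\[
G_U(a,x)H_U(x,b)H_U(a,b)^{-1}\,dx,
\]
where $H_U$ is the Poisson kernel, and this is at most $C\,dx$ on $\oB(0,2r)$. Given $x$, the reversed first part
$X^1$ and the second part $X^2$ are independent Doob transforms of Brownian motion from $x$, by $G_U(\cdot,a)$ and
$H_U(\cdot,b)$. By Harnack's inequality, until they leave $B(0,1/4)$ their joint law is at most $C$ times that of
two independent Brownian motions.

Suppose that at least $(\kappa-1)/2$ excursions come after the $i$th. (Otherwise that many come before it, and we
exchange the roles of $X^1$ and $X^2$.) Let $K$ be the trace of $X^1$ from the time it reaches radius $1/8$ until it
has moved a further distance $1/16$. Then $K\subset\An(0,2r,1/4)$, and \eqref{approxcut} requires that
\begin{enumerate}
\item[(a)] $X^1$ and $X^2$, stopped at radius $1/8$, meet only in $\oB(0,2r)$;
\item[(b)] all later excursions avoid $K$.
\end{enumerate}
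Let $\capa(K)$ be the capacity of $K$ for the kernel $G_U$. Brownian motion started at radius $1/2$ hits $K$ before
leaving $U$ with probability at least $c\capa(K)$. By Harnack's inequality, the same holds when its exit point
is prescribed. Since $(1-p)^{(\kappa-1)/2}\le2/(\kappa p)$ for $0<p\le1$, the probability of (b) given
$X^1,X^2$ is at most $C/(\kappa\capa(K))$.

For an unconditioned Brownian motion $X$ started at radius $1/8$, we claim that $\E[1/\capa(K)]\le C$. Let $\sigma$
be the minimum of $1$ and the time needed to move a distance $1/16$. We have $G_U(x,x')\le C|x-x'|^{-(d-1)/2}$.
Testing the energy with the normalized occupation measure of $X[0,\sigma]$ gives
\[
\frac1{\capa(K)}\le C\sigma^{-2}\int_0^1\!\!\int_0^1|X(s)-X(t)|^{-(d-1)/2}\,ds\,dt .
\]
The integrand has $L^2$ norm $C|s-t|^{-(d-1)/4}$, and $\E[\sigma^{-4}]<\infty$. The claim follows from the
Cauchy--Schwarz inequality.

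For two Brownian motions, (a) has probability at most $Cr^\xi$ by Lemma \ref{L:pair}(iii). The strong Markov property
at radius $1/8$ and integration over $x$ now give $\E_y[\Lambda_i\,|\,\sG]\le Cr^{d+\xi}/\kappa$. Sum over $i$ and use
\eqref{PE}.
\end{proof}

To apply Lemma \ref{L:SLND} at $n$ points we need many disjoint annuli, and we can afford to lose only a constant
factor per point. As in the nearest-neighbor bound of \cite[Lemma 2.6]{LX}, the reason this is possible is that
each point can be charged only a bounded number of times. For distinct points $z_{-1}=0$, $z_0=y$,
$z_1,\dots,z_n$ in $B(0,1)$, put
\[
l_k=\min_{-1\le i<k}|z_k-z_i|,\qquad 1\le k\le n .
\]

\begin{lemma}\label{L:annuli}
There is $C=C(d)$ such that for all such points and all $\eps\in(0,1/2)$, one can find a list of at most $Cn$
annuli $\An(v_i,r_i,R_i)$ with the following properties:
\begin{enumerate}
\item[(i)] $v_i\in\{z_1,\dots,z_n\}$, $\eps\le r_i<R_i\le1$, and $0,y\notin\oB(v_i,R_i)$;
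\item[(ii)] $\oB(v_i,R_i)$ is disjoint from all earlier annuli in the list;
\item[(iii)] $\prod_i(r_i/R_i)\le C^n\prod_{k=1}^n(\eps/l_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\{z_{-1},\dots,z_n\}$. Choose $V_0\subset V_1\subset\cdots$ so that $V_j$ is a maximal subset of $V$ with
mutual distances at least $2^{-j}$. For $v\in V_j$, call the pair $(v,j)$ \emph{crowded} if
$2^{-j-3}\le|z-v|<2^{-j+3}$ for some $z\in V$.

There are at most $Cn$ crowded pairs. To see this, take $v'\in V_{j+3}$ with $|z-v'|<2^{-j-3}$. Then
$0<|v-v'|<2^{-j+4}$. Charge $(v,j)$ to whichever of $v,v'$ enters the sequence of nets later, with ties broken
arbitrarily. If that point $w$ first appears in $V_b$, then $b\le j+3$ and $2^{-b}\le|v-v'|$, so $|j-b|\le3$.
Thus $w$ leaves at most seven choices for $j$. For each of them, $v$ lies in $V_j\cap B(w,2^{-j+4})$, a set of
bounded cardinality.

Let $V_j'$ consist of the points of $V_j$ at distance more than $2^{-j}$ from both $0$ and $y$. These sets increase
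with $j$. Each $z_k$ with $l_k\ge2^{1-j}$ is at distance less than $2^{-j}$ from a point of $V_j'$, and different
such $k$ give different points. Let $J$ be the largest integer with $2^{-J-1}\ge\eps$. Call $(v,j)$ \emph{good} if
$j\le J$, $v\in V'_j$, and $(v,j)$ is not crowded. The number of good pairs is at least
\begin{equation}\label{goodpairs}
\sum_{j=0}^J\#\{k:l_k\ge2^{1-j}\}-Cn\ \ge\ \sum_{k=1}^n\log_2(l_k/\eps)-Cn .
\end{equation}
For each $v$ and each maximal run $j_1,\dots,j_2$ of consecutive $j$ for which $(v,j)$ is good, take the annulus
$\An(v,2^{-j_2-1},2^{-j_1})$. The number of runs is at most $n$ plus the number of crowded pairs. Property (i) is
clear, and (iii) follows from \eqref{goodpairs}.

List the annuli in order of nondecreasing $j_1$. Consider a run $(v;j_1,j_2)$ and a later run $(v';j_1',j_2')$.
If $v=v'$, then (ii) is clear. Otherwise $v$ and $v'$ both lie in $V_{j_1'}$ and $(v',j_1')$ is not crowded, so
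$|v-v'|\ge8\cdot2^{-j_1'}$. Every $x\in\oB(v',2^{-j_1'})$ therefore satisfies $7/8\le|x-v|/|v'-v|\le9/8$.
No pair in the first run is crowded, so $|v'-v|\notin[2^{-j_2-3},2^{-j_1+3})$. This proves (ii).
\end{proof}

The following is the Euclidean form of the Voronoi estimate \cite[Lemma 2.3]{LX}. We include its short proof.

\begin{lemma}\label{L:Voronoi}
For all Borel sets $S\subset\R^d$ and distinct points $x_1,\dots,x_k\in\R^d$,
\[
\int_S\Big[\min_{i\le k}|x-x_i|\Big]^{-\eta}dx\le Ck^{\eta/d}|S|^{1-\eta/d}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_k$ be the Voronoi cells of the points in $S$. Comparison with the ball of the same volume
about $x_i$ gives $\int_{\Gamma_i}|x-x_i|^{-\eta}dx\le C|\Gamma_i|^{1-\eta/d}$. Sum over $i$ and apply Jensen's inequality.
\end{proof}

Define a finite measure on paths by
\[
\M[F]=\int_0^\infty\E\big[F(W|_{[0,t]});\,W[0,t]\subset B(0,1)\big]\,dt .
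\]
By (M) and scaling, $\M$-almost every path has a Minkowski measure on its cut points, again denoted by $\mu$.

\begin{proposition}\label{P:mom}
There is $C=C(d)$ such that, for $n\ge1$ and for points and $\eps$ as in Lemma \ref{L:annuli},
\begin{equation}\label{npoint}
\P_y\{\dist(z_k,A(\gamma))\le\eps\text{ for }1\le k\le n\}\le C^n\prod_{k=1}^n(\eps/l_k)^\eta .
\end{equation}
Moreover, for all $n\ge1$ and $r>0$,
\begin{equation}\label{moments}
\M\big[\mu(\R^d)^n\big]\le C^n(n!)^{\eta/d},\qquad
\M\Big[\int\mu(B(x,r))^n\,\mu(dx)\Big]\le C^n(n!)^{\eta/d}r^{n\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
The event in \eqref{npoint} implies all the events $E(v_i,r_i,R_i)$. By \eqref{meas} and Lemma \ref{L:annuli}(ii),
those that precede the $i$th belong to $\sG(v_i,R_i)$. Apply Lemma \ref{L:SLND} repeatedly, starting from the end
of the list. This gives the bound $\prod_iC(r_i/R_i)^\eta$, and \eqref{npoint} follows because there are at most
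$Cn$ factors.

Let $O\subset B(0,1)^n$ be open. Then $\mu^{\otimes n}(O)\le\liminf_{\eps\to0}(\mu^\eps)^{\otimes n}(O)$. By Fatou's lemma,
\eqref{disint} and \eqref{npoint},
\[
\M[\mu^{\otimes n}(O)]\le C^n\sup_y\int_O\prod_{k=1}^nl_k^{-\eta}\,dz_1\cdots dz_n .
\]
Take $O=B(0,1)^n$ and integrate out $z_n,z_{n-1},\dots,z_1$ in turn. By Lemma \ref{L:Voronoi}, the variable $z_k$
contributes at most $C(k+1)^{\eta/d}$. This proves the first bound in \eqref{moments}. For the second, use $n+1$
points and restrict $z_2,\dots,z_{n+1}$ to $B(z_1,r)$. Each of these contributes at most $C(k+1)^{\eta/d}r^\alpha$.
\end{proof}

We return to the path $W|_{[0,1]}$, and put $Y=\mu(\R^d)$ and $M=\max_{t\le1}|W(t)|$. For a deterministic
interval $I$, let $Y_I$ be the total content of $A(W|_I)$. It has the law of $|I|^{\alpha/2}Y$.

\begin{corollary}\label{C:tail}
For all $u>0$,
\[
\P\{Y>uM^\alpha\}\le C\exp(-cu^{d/\eta}),\qquad\P\{Y>u\}\le C\exp(-cu^{2/\xi}).
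\]
\end{corollary}

\begin{proof}
Let $Z=Y/M^\alpha$. By scaling,
\[
\M[\mu(\R^d)^n]=\E\Big[Y^n\int_0^{M^{-2}}t^{n\alpha/2}\,dt\Big]=\frac{\E[Z^nM^{-2}]}{1+n\alpha/2}.
\]
Hence $\E[Z^n]\le(\E[Z^{2n}M^{-2}]\,\E[M^2])^{1/2}\le C^n(n!)^{\eta/d}$. Markov's inequality gives the first bound.
It also follows that $Y$ has finite moments of all orders.

For the second bound we use a moment recursion of the kind used for random cascades \cite{KP}.
A cut time of a path is a cut time of every subpath that contains it, so
\begin{equation}\label{subadd}
Y_{[0,n]}\le Y_{[0,1]}+\dots+Y_{[n-1,n]},
\end{equation}
and the terms on the right are independent copies of $Y$. With $a_p=\E[Y^p]/p!$, the case $n=2$ gives
$(2^{p\alpha/2}-2)a_p\le\sum_{i=1}^{p-1}a_ia_{p-i}$. Since $2^{p\alpha/2}-2\ge p$ for large $p$, induction gives
$a_p\le C^p$. Thus $\E[e^{\lambda Y}]\le e$ for some $\lambda>0$. By \eqref{subadd} and scaling,
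$\P\{Y>2\lambda^{-1}n^{1-\alpha/2}\}\le e^{-n}$ for all $n$. Finally, $1-\alpha/2=\xi/2$.
\end{proof}

\section{H\"older conditions for the Minkowski content}\label{S:Holder}

To treat cut points and cut times together, we move all measures to the time axis. Call a cut time $t$ of
$\gamma$ \emph{simple} if $\gamma(s)\ne\gamma(t)$ for all $s\ne t$.

\begin{lemma}\label{L:simple}
Let $\gamma:[a,b]\to\R^d$ be continuous.
\begin{enumerate}
\item[(i)] All but countably many cut times of $\gamma$ are simple.
\item[(ii)] Let $t$ be a simple cut time, and let the closed interval $J$ be a neighborhood of $t$ in $[a,b]$. Then
$\cT(\gamma)$ and $\cT(\gamma|_J)$ coincide near $t$, and $A(\gamma)$ and $A(\gamma|_J)$ coincide near $\gamma(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). A cut time that is not simple is an endpoint of a loop, and hence of a component of $[a,b]\setminus\cT(\gamma)$.

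(ii). Suppose that times $u_n\to t$ lie in loops not contained in $J$. A subsequential limit gives $v\le t\le w$ with
$v<w$ and $\gamma(v)=\gamma(w)$, which is impossible. This proves the first claim. The second follows because
$\gamma$ is close to $\gamma(t)$ only at times close to $t$.
\end{proof}

Suppose that a Borel measure $m_\gamma$ on $\R$ is assigned measurably to each continuous path $\gamma$ on a compact
interval. We write $m$ for $m_{W|_{[0,1]}}$, and call the family \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(F1)] The measure $m_\gamma$ has no atoms and is carried by $\cT(\gamma)$. For every closed subinterval $J$ and
Borel set $S\subset J$, we have $m_\gamma(S)=m_{\gamma|_J}(S\cap\cT(\gamma))$.
\item[(F2)] If $\tilde\gamma(\lambda^2t+s)=\lambda O\gamma(t)+x$ for all $t$, with $\lambda>0$ and $O$ orthogonal, then
$m_{\tilde\gamma}(\lambda^2S+s)=\lambda^\alpha m_\gamma(S)$.
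\item[(F3)] The measure $m$ is finite a.s., and $\P\{m\ne0\}>0$.
\end{itemize}

The Minkowski content gives an example. For a general path $\gamma$, take the vague limit of
$\eps^{-\eta}{\bf 1}\{\dist(x,A(\gamma))\le\eps\}\,dx$ on the largest open set where it exists, and remove its atoms.
Call the result $\mu_\gamma$, and put
\[
\nu_\gamma(S)=\mu_\gamma\big(\gamma(S\cap\cT(\gamma))\big).
\]
This is a measure by Lemma \ref{L:simple}(i), and (F1) follows from Lemma \ref{L:simple}(ii). Condition (F2) is
immediate and (F3) is (M). Note that $\mu$ is the image of $\nu$ under $W$. The families
\[
m^\varphi_\gamma(S)=\cH^\varphi\big(\gamma(S\cap\cT(\gamma))\big),\qquad m^\psi_\gamma(S)=\cH^\psi(S\cap\cT(\gamma))
\]
also satisfy (F1). They satisfy (F2) because $\varphi$ and $\psi$ vary regularly with indices $\alpha$ and $\alpha/2$.

We compare these measures by the density theorem of Rogers and Taylor \cite{RT}. For $g\in\{\varphi,\psi\}$, a
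finite Borel measure $\pi$ on Euclidean space, and $\overline D(x)=\limsup_{r\to0}\pi(B(x,r))/g(r)$, it states that
every Borel set $S$ satisfies
\begin{equation}\label{RT}
\pi(S)\le Cu\,\cH^g(S)\ \text{ if }\overline D\le u\text{ on }S,\qquad
\cH^g(S)\le Cu^{-1}\pi(S)\ \text{ if }\overline D\ge u\text{ on }S.
\end{equation}

The following notation is used here and in the next section. For $\rho>0$, let $\cT_\rho$ be the set of simple
cut times $t\in\cT$ such that both $W[0,t]$ and $W[t,1]$ leave $\oB(W(t),2\rho)$. Almost surely,
$\cT\setminus\bigcup_k\cT_{1/k}$ is countable. Extend $W$ to a two-sided Brownian motion. For $I=[a,b]\subset[0,1]$, let
$\Delta_I$ be the diameter of $W(I)$. Given the increments of $W$ on $I$, the \emph{arms}
\begin{equation}\label{arms}
s\mapsto W(b+s)-W(a),\qquad s\mapsto W(a-s)-W(a)
\end{equation}
are independent Brownian motions started in $\oB(0,\Delta_I)$. If $I$ meets $\cT_\rho$ and $\Delta_I\le\rho$, then the
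arms reach radius $\rho$ within the time interval $[0,1]$ and without meeting. So (L1) gives
\begin{equation}\label{onepoint}
\P\{I\cap\cT_\rho\ne\varnothing\mid\text{increments of $W$ on }I\}\le C(\Delta_I/\rho)^\xi .
\end{equation}

\begin{theorem}\label{T:Holder}
There is a constant $C$ such that almost surely
\[
\limsup_{r\to0}\frac{\mu(B(x,r))}{\varphi(r)}\le C\quad\text{for $\mu$-a.e. }x,\qquad
\limsup_{r\to0}\frac{\nu([t-r,t+r])}{\psi(r)}\le C\quad\text{for $\nu$-a.e. }t .
\]
Consequently, $\nu\le Cm^\varphi$ and $\nu\le Cm^\psi$ a.s.
\end{theorem}

\begin{proof}
Let $r=2^{-k}$ with $k$ large. For the first bound we argue as in \cite[Theorem 3.1]{LX}. If $u$ is a large
constant, then \eqref{moments} with $n=\lceil\log k\rceil$ gives
\[
\M\big[\mu\{x:\mu(B(x,r))>u\varphi(r)\}\big]\le(C/u)^n\le k^{-2}.
\]
By the Borel--Cantelli lemma and the doubling property of $\varphi$, the first bound holds for $\M$-almost every
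path. The set of paths for which it fails is invariant under Brownian scaling, so its indicator $F$ satisfies
$0=\M[F]=\E[F(W|_{[0,1]})M^{-2}]$. Hence the bound holds a.s.

For the second bound, fix $\rho$. Let $S_k$ be the set of $t\in\cT_\rho\cap[r,1-r]$ with
$\nu([t-r,t+r])>u\psi(r)$. Each such interval $[t-r,t+r]$ lies in one of the intervals $I=[ir,(i+3)r]\subset[0,1]$,
$i\in\Z$. Also $\nu(I)\le Y_I$ by (F1). We use \eqref{onepoint}, scaling, the identity $\alpha+\xi=2$, and the
Cauchy--Schwarz inequality to get
\[
\E[\nu(S_k)]\le C\rho^{-\xi}\sum_I\E\big[Y_I\Delta_I^\xi;\,Y_I>u\psi(r)\big]
\le C\rho^{-\xi}\,\P\{Y>cu(\log k)^{\xi/2}\}^{1/2}.
\]
By Corollary \ref{C:tail}, this is summable in $k$ for a large $u$ that does not depend on $\rho$. The second bound
follows from the Borel--Cantelli lemma on letting $\rho\to0$. The last assertion follows from \eqref{RT}.
\end{proof}

\section{Lower bounds for the upper densities}\label{S:dense}

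In this section $(m_\gamma)$ is an arbitrary admissible family, and constants may depend on it. Our goal is
Proposition \ref{P:upper}. We first show that a nearly straight piece of the path can carry mass. Let $\theta=1/100$.

\begin{lemma}\label{L:block}
With positive probability, $|W(t)-te_1|\le\theta$ for all $t\in[0,1]$ and $m([1/3,2/3])>0$.
\end{lemma}

\begin{proof}
Let $\omega$ be a path from $0$ of duration $\ell<1/6$. Let $\Phi(\omega)$ be the probability of the stated event
when the increments on $[1/2,1/2+\ell]$ are those of $\omega$ and the other increments are Brownian.
For rational $0<a<b<1$ and rational $\lambda\in(0,1/3)$, the path
\[
\omega_{a,b,\lambda}(s)=\lambda\big(W(a+s/\lambda^2)-W(a)\big),\qquad0\le s\le\ell=\lambda^2(b-a),
\]
is a Brownian motion, so the probability in the lemma equals $\E[\Phi(\omega_{a,b,\lambda})]$. There are countably
many triples. By (F3), it suffices to show that on $\{m\ne0\}$ we have $\Phi(\omega_{a,b,\lambda})>0$ for one of them.

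The support of $m$ is then uncountable, so it contains a simple cut time $t\in(0,1)$. Take an open ball $U$ about
$W(t)$ whose closure contains neither $W(0)$ nor $W(1)$. Let $(\sigma,\sigma')$ be the component of $W^{-1}(U)$ that
contains $t$, and choose rationals with $\sigma<a<t<b<\sigma'$. The points $W(\sigma)$ and $W(\sigma')$ of $\partial U$
are distinct. We can therefore join them to infinity by two disjoint curves that otherwise lie outside
$\overline U$, and that eventually follow the line $W(a)+\R e_1$ in the negative and positive directions
respectively. This extends $W|_{[\sigma,\sigma']}$ to a curve for which $t$ is still a simple cut time.

Shrink this curve by a small rational factor $\lambda$, move the image of $W(a)$ to $e_1/2$, and truncate the curve
at $0$ and $e_1$. After reparametrizing the parts outside $[a,b]$, we obtain a path $g$ on $[0,1]$ with
$|g(s)-se_1|<\theta/2$ whose increments on $I=[1/2,1/2+\ell]$ are those of $\omega_{a,b,\lambda}$. The time $t'$
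that corresponds to $t$ is a simple cut time of $g$ in the interior of $I$. So there is a closed interval
$J\subset I$, with $t'$ in its interior, such that
\begin{equation}\label{stable}
g[0,\min I]\cap g[\min J,1]=\varnothing,\qquad g[0,\max J]\cap g[\max I,1]=\varnothing .
\end{equation}
By (F1) and (F2), $m_{g|_I}(J)>0$. By \eqref{stable}, each cut time of $g|_I$ in $J$ is a cut time of $g$, so
$m_g(J)>0$. Condition \eqref{stable} is open in the uniform norm. Hence the same conclusion holds for every path
that is close enough to $g$ and has the same increments on $I$. The support theorem, applied to the two outer
pieces, gives $\Phi(\omega_{a,b,\lambda})>0$.
\end{proof}

\begin{lemma}\label{L:chain}
There is $c>0$ with the following property. Let $g:[0,L]\to\R^d$ be a self-avoiding nearest-neighbor path in
$\Z^d$ from $0$, traversed at unit speed. With probability at least $c^L$, we have $|W-g|\le3\theta$ on $[0,L]$ and
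$m_{W|_{[0,L]}}([i-1,i])\ge c$ for every odd $i\le L$.
\end{lemma}

\begin{proof}
For odd $i$, require the increments on $[i-1,i]$ to satisfy a rotated version of the event in Lemma \ref{L:block},
with mass at least $c$. For even $i$, require $W$ to stay within $\theta$ of the linear motion from $W(i-1)$ to
$g(i)$. Then $|W(i)-g(i)|$ is at most $\theta$ for even $i$ and at most $2\theta$ for odd $i$. If $c$ is small, each
step has conditional probability at least $c$, and $|W-g|\le3\theta$ throughout.

Since $|g(v)-g(w)|\ge\min(1,|v-w|/\sqrt2)$, every loop of $W|_{[0,L]}$ has length at most $9\theta<1/3$. So the cut
times of $W|_{[i-1,i]}$ in the middle third of that interval are cut times of $W|_{[0,L]}$. Now use (F1).
\end{proof}

\begin{lemma}\label{L:snake}
Fix $\beta\in(0,1]$. Let $j\ge2$ be an integer, let $X$ be a Brownian motion started at a unit vector $x$, and let
$T$ be its hitting time of radius $e$. With probability at least $\exp(-Cj^d)$:
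\begin{enumerate}
\item[(i)] $X[0,T]$ lies within distance $\beta/3$ of the ray $\{ux:u\ge1\}$;
\item[(ii)] there are times $s'<s\le j^{d-2}$ with $X[0,s]\subset B(0,2)$, $X[s',T]\cap\oB(0,1)=\varnothing$, and
$m_{X|_{[0,T]}}([s',s])\ge cj^\eta$.
\end{enumerate}
On this event, the mass of $[s',s]$ is unchanged if $X|_{[0,T]}$ is preceded by a path in $\oB(0,1)$ and followed by a
path that avoids $B(0,2)$. The constants may depend on $\beta$.
\end{lemma}

\begin{proof}
We may take $x=e_1$. Let $\delta=\beta/(8j)$. Let $g$ step from $0$ to $e_1$ and then visit each vertex of
$e_1+\{0,\dots,j-1\}^d$ once, completing the slices in increasing order of the first coordinate. This takes $j^d$
steps. Let it then make $\lceil2/\delta\rceil$ steps in the direction $e_1$. Its length is at most $Cj^d$.

Apply Lemma \ref{L:chain} to $t\mapsto\delta^{-1}(X(\delta^2t)-e_1)$. On the event of that lemma, $X$ reaches radius $e$
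during the final straight part of $g$, and (i) holds. Take $s'=2\delta^2$ and $s=j^d\delta^2$. Then $X[0,s]\subset B(0,2)$,
and the first coordinate of $X$ exceeds $1$ on $[s',T]$. By (F1) and (F2), the mass of $[s',s]$ is at least
$cj^d\delta^\alpha\ge cj^\eta$. This proves (ii).

Finally, consider a loop of the extended path that contains a time in $[s',s]$. It starts at a point of $B(0,2)$,
so it ends before time $T$. It then ends outside $\oB(0,1)$, so it starts after time $0$. Thus no cut time in
$[s',s]$ is lost, and (F1) applies.
\end{proof}

We now insert this event into a pair of non-intersecting paths, with the notation of Section \ref{S:mom}.
Let $\mathrm{Sep}_k$ be the event that $N_k$ occurs and
\[
\dist\big(W^i(T^i_k),\,W^{3-i}[0,T^{3-i}_k]\big)\ge\beta e^k,\qquad i=1,2 .
\]
We use Lawler's separation lemma and the accompanying lower bound \cite[Section 3]{L96}. See also \cite{L98}, and
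\cite[Section 3]{LV} for a detailed account when $d=3$.
\begin{itemize}
\item[(L2)] There are $\beta\in(0,1]$ and $c>0$, depending only on $d$, such that
$\P(\mathrm{Sep}_{k+1}\,|\,\sF_k)\ge c\,\P(N_{k+1}\,|\,\sF_k)$ for all $k\ge0$.
\item[(L3)] For each $\eps>0$ there is $c>0$ such that, if the starting points $x_1,x_2$ are unit vectors with
$|x_1-x_2|\ge\eps$, then for all $n\ge0$,
\[
\P\big(N_n,\ W^i[0,T^i_n]\cap\oB(0,1)\subset B(x_i,\eps)\text{ for }i=1,2\big)\ge ce^{-\xi n}.
\]
\end{itemize}
For integers $h,j\ge2$ and $k\ge0$, let $Q_k\in\sF_{k+2h}$ be the event that some $s\in[T_{k+h},T_{k+h+1}]$ satisfies
\begin{equation}\label{Qk}
s-T_{k+1}\le C_1j^{d-2}e^{2(k+h)},\qquad
m_{W^1|_{[T_k,T_{k+2h}]}}([T_{k+h},s])\ge C_1^{-1}j^\eta e^{\alpha(k+h)} .
\end{equation}

\begin{lemma}\label{L:trial}
There are constants $C_1,C_2$ such that for all $h,j,k$ as above and $n\ge k+2h$,
\[
\P(N_n\cap Q_k\,|\,\sF_k)\ge\exp(-C_2j^d)\,\P(N_n\,|\,\sF_k).
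\]
\end{lemma}

\begin{proof}
By (L1) and (L2), $\P(N_n\,|\,\sF_k)\le Ce^{-\xi(n-k)}\P(\mathrm{Sep}_{k+1}\,|\,\sF_k)$. It is therefore enough to prove that
\begin{equation}\label{goal}
\P(N_n\cap Q_k\,|\,\sF_{k+1})\ge\exp(-Cj^d)\,e^{-\xi(n-k)}\quad\text{on }\mathrm{Sep}_{k+1}.
\end{equation}
On $\mathrm{Sep}_{k+1}$, (L3) with $\eps=\beta$ gives $\P(N_{k+h-1}\,|\,\sF_{k+1})\ge ce^{-\xi h}$. By (L2), the same bound
holds for $\mathrm{Sep}_{k+h}$. Lemma \ref{L:pair}(i) and scaling give
$\E[T_{k+h}-T_{k+1};N_{k+h}\,|\,\sF_{k+1}]\le Ce^{2(k+h)}e^{-\xi h}$. So, for large $C_1$,
\begin{equation}\label{septime}
\P\big(\mathrm{Sep}_{k+h},\ T_{k+h}-T_{k+1}\le(C_1-1)e^{2(k+h)}\,\big|\,\sF_{k+1}\big)\ge ce^{-\xi h}.
\end{equation}

Suppose that this event occurs. Rescale so that $e^{k+h}$ becomes $1$, and let $x_1,x_2$ be the current endpoints.
The nearest-point projection onto $\oB(0,1)$ is $1$-Lipschitz. Hence the ray $\{ux_i:u\ge1\}$ is at distance at least
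$\beta$ from the other ray and from the past of the other path. Until they reach radius $e$, require $W^1$ to realize
the event of Lemma \ref{L:snake} and $W^2$ to stay within $\beta/3$ of its ray. This has conditional probability at
least $\exp(-Cj^d)$. The paths are then still disjoint, and each new endpoint is at distance at least $\beta/3$ from
the other path.

Now apply (L3) at radius $e$, with $\eps=\beta/(4e)$. With conditional probability at least $ce^{-\xi(n-k-h)}$, the
event $N_n$ occurs and $W^1$ does not return to $B(0,2)$ before $T_n$. By Lemma \ref{L:snake} and (F2), the event
$Q_k$ then occurs, provided that $C_1$ is large. Multiplying these two probabilities by \eqref{septime} proves
\eqref{goal}.
\end{proof}

\begin{proposition}\label{P:upper}
For every admissible family there is a constant $C$ such that $m^\varphi\le Cm$ and $m^\psi\le Cm$ a.s.
\end{proposition}

\begin{proof}
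Fix $\rho>0$. We first remove a null set of times, and then bound the upper densities at the remaining points of
$\cT_\rho$.

(1). For a large integer $q$, put
\[
h=\lfloor q^{1/3}\rfloor,\qquad j=\big\lfloor\big((\log q)/(6C_2)\big)^{1/d}\big\rfloor .
\]
Divide $[0,1]$ into closed intervals $I$ of length $4^{-q}$, and let $\delta_I=\max(\Delta_I,2^{-q})$. Condition on the
increments on $I$, and suppose that $\delta_I\le q2^{-q}$. Let $W^1$ and $W^2$ be the forward and backward arms
\eqref{arms}, after Brownian scaling by $1/\delta_I$. Let $n=\lfloor\log(\rho/\delta_I)\rfloor$. For large $q$ we have
$2h^2\le n\le q$.

Call $I$ \emph{bad} if $\delta_I\le q2^{-q}$, the event $N_n$ occurs, and at least one of the following fails:
\begin{enumerate}
\item[(a)] $Q_k$ occurs for some $k\in\{0,2h,4h,\dots,2h(h-1)\}$;
\item[(b)] $W^1[T_{i+h-1},T_n]\cap\oB(0,e^i)=\varnothing$ for all integers $0\le i\le n-h+1$;
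\item[(c)] $T_i\le e^{2i+h}$ for all integers $0\le i\le n$.
\end{enumerate}
By $h$ applications of Lemma \ref{L:trial}, the probability that $N_n$ occurs and (a) fails is at most
$(1-q^{-1/6})^h\,\P(N_n)$. By Lemma \ref{L:pair}(i) and (ii), the probability that $N_n$ occurs and (b) or (c) fails is at
most $Cqe^{-h/2}e^{-\xi n}$. Hence
\[
\P\{I\text{ is bad}\}\le C\rho^{-\xi}(q2^{-q})^\xi\exp(-cq^{1/6}).
\]
Since $\alpha+\xi=2$, it follows that
\[
\E\sum_{I\text{ bad}}\big[\varphi(q2^{-q})+\psi(4^{-q})\big]\le C\rho^{-\xi}q^3\exp(-cq^{1/6}),
\]
which is summable in $q$. Let $\mathcal N$ be the set of times that lie in a bad interval for infinitely many $q$.
Then $\cH^\varphi(W(\mathcal N))=\cH^\psi(\mathcal N)=0$ a.s.

(2). By L\'evy's modulus of continuity, a.s.\ $\delta_I\le q2^{-q}$ for all $I$ once $q$ is large.
Let $t\in\cT_\rho\setminus\mathcal N$, let $q$ be large, and let $I$ contain $t$. Then $N_n$ occurs and $I$ is not bad, so
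(a), (b) and (c) hold. Take $k$ as in (a) and $s$ as in \eqref{Qk}, and put $R=\delta_Ie^{k+h}$. Then
\[
2^{-q}\le R\le q2^{-q}\exp(2q^{2/3}).
\]
In what follows, we identify times of $W^1$ with the corresponding times of $W$.

We claim that every loop $(v,w)$ of $W|_{[0,1]}$ that contains a time in $[T_{k+h},s]$ lies in $[T_k,T_{k+2h}]$.
Since $t$ is a cut time, $v\ge t$. So $W(w)=W(v)$ lies in $\oB(0,e^{k+h+1})$ in the rescaled coordinates, and
$|W(w)-W(t)|<4R$ in the original ones. Since $t$ is simple, the part of $W[t,1]$ after the first exit from
$B(W(t),\rho/4)$ is at a positive distance from $W(t)$, and this distance does not depend on $q$. For large $q$
this excludes $w\ge T_n$. Next, (b) with $i=k+h+1$ excludes $w\in[T_{k+2h},T_n]$. Finally, $v<T_k$ would put
$W(w)$ in the rescaled ball $\oB(0,e^k)$, which contradicts (b) with $i=k$. This proves the claim.

(3). By the claim and (F1), all of the mass in \eqref{Qk} belongs to $m$. Let $J$ be the interval from $t$ to $s$ in the
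original time scale. By \eqref{Qk}, (F2) and (c),
\[
m(J)\ge C_1^{-1}j^\eta R^\alpha,\qquad W(J)\subset B(W(t),4R),\qquad|J|<r:=(C_1+2)j^{d-2}R^2 .
\]
Both $R$ and $r$ tend to $0$ as $q\to\infty$, and $\log\log(1/R)$ and $\log\log(1/r)$ are at most $Cj^d$. Since
$(d-2)\alpha/2+d\xi/2=\eta$, we obtain
\[
\varphi(4R)\le Cj^\eta R^\alpha,\qquad\psi(r)\le Cj^{\eta}R^\alpha .
\]
Thus the upper $\psi$-density of $m$ at $t$ and the upper $\varphi$-density of $m\circ W^{-1}$ at $W(t)$ are at least a
constant $c>0$, which does not depend on $\rho$. Let $\rho\to0$ along a sequence, and apply \eqref{RT} and
Lemma \ref{L:simple}(i).
\end{proof}

\section{The exact Hausdorff measure of cut points and cut times}\label{S:exact}

Proposition \ref{P:upper} applies to any part of an admissible family that is selected by a local rule.
This yields a uniqueness theorem that needs no moment assumption.

\begin{theorem}\label{T:unique}
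For every admissible family there is a deterministic constant $K\in(0,\infty)$ such that $m=K\nu$ a.s.
\end{theorem}

\begin{proof}
By Theorem \ref{T:Holder} and Proposition \ref{P:upper}, every admissible family satisfies
\begin{equation}\label{dom}
\nu\le Cm\quad\text{a.s.},
\end{equation}
with a constant that depends on the family. Define
\[
f_\gamma(t)=\limsup_{r\to0}\frac{\nu_\gamma((t-r,t+r))}{m_\gamma((t-r,t+r))},
\]
where undefined ratios are read as $\infty$, and write $f$ for $f_{W|_{[0,1]}}$. By \eqref{dom} and the differentiation
theorem for measures, $\nu(dt)=f(t)\,m(dt)$ a.s.

The function $f_\gamma$ is invariant under the transformations in (F2). By Lemma \ref{L:simple}(ii) and (F1), we have
$f_\gamma(t)=f_{\gamma|_J}(t)$ at each simple cut time $t$ in the interior of $J$. So for $u>0$ the family
$m^u_\gamma={\bf 1}\{f_\gamma<u\}\,m_\gamma$ satisfies (F1) and (F2). Let
\[
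u_*=\inf\{u>0:\P\{m^u\ne0\}>0\}<\infty .
\]
By the definition of $u_*$, a.s.\ $f\ge u_*$ holds $m$-a.e. If $u>u_*$, then $(m^u_\gamma)$ is admissible. Applying
\eqref{dom} to this family gives $u\,m\{f\ge u\}\le\nu\{f\ge u\}=0$ a.s. Therefore $f=u_*$ holds $m$-a.e., and
$\nu=u_*m$ a.s. Since $\P\{\nu\ne0\}>0$, we have $u_*>0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{T:main}
Let $d\in\{2,3\}$, and let $\varphi$ and $\psi$ be given by \eqref{gauges}. There are constants
$K_1,K_2\in(0,\infty)$, depending only on $d$, such that almost surely, for all Borel sets $F\subset\R^d$,
\[
\cH^\varphi(A\cap F)=K_1\,\mu(F),\qquad\cH^\psi\big(\cT\cap W^{-1}(F)\big)=K_2\,\mu(F).
\]
Moreover, $0<\cH^\varphi(A)<\infty$ and $0<\cH^\psi(\cT)<\infty$ a.s.
\end{theorem}

\begin{proof}
By Theorem \ref{T:Holder}, and Proposition \ref{P:upper} applied to $\nu$, both $m^\varphi$ and $m^\psi$ lie between $c\nu$
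and $C\nu$. Thus both families are admissible, and Theorem \ref{T:unique} gives the two identities. Finiteness
follows from (M).

It remains to show that $\nu\ne0$ with probability one. Let $\tau_k$ be the first time at which $|W|=e^{-k}$.
For $k\ge2$, let $E_k$ be the event that $W|_{[\tau_k,\tau_{k-1}]}$ realizes the scaled event of Lemma \ref{L:snake} for
the family $(\nu_\gamma)$, with $j=2$ and $\beta=1$, and that $W[\tau_{k-1},\tau_0]$ avoids $B(0,2e^{-k})$. On $E_k$,
the measure $\nu_{W|_{[0,\tau_0]}}$ charges $[\tau_k,\tau_{k-1}]$. Put $p_k=1/k$ if $d=2$ and $p_k=1$ if $d=3$. The exit
probabilities of annuli and the strong Markov property give
\[
cp_k\le\P(E_k)\le Cp_k,\qquad\P(E_i\cap E_k)\le Cp_ip_{k-i}\quad(i<k).
\]
Since $\sum p_k=\infty$, the Kochen--Stone lemma shows that infinitely many $E_k$ occur with positive probability.
In that case $0$ lies in the support of $\nu_{W|_{[0,\tau_0]}}$.

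Almost surely, $W$ never returns to $0$. By Lemma \ref{L:simple}(ii) and (F1), whether $0$ lies in the support of
$\nu_{W|_{[0,s]}}$ then does not depend on $s>0$. By Blumenthal's zero-one law, this event has probability one.
\end{proof}

In particular, the ordinary Hausdorff measures of $A$ and $\cT$ in their respective dimensions are zero a.s.
We close by showing that both exponents in Corollary \ref{C:tail} are sharp. In the plane, both equal $8/5$.

\begin{theorem}\label{T:tail}
There are constants $c,C$ such that for all large $u$,
\begin{align*}
\exp(-Cu^{d/\eta})&\le\P\{Y>uM^\alpha\}\le\exp(-cu^{d/\eta}),\\
\exp(-Cu^{2/\xi})&\le\P\{Y>u\}\le\exp(-cu^{2/\xi}).
\end{align*}
\end{theorem}

\begin{proof}
The upper bounds follow from Corollary \ref{C:tail}. Apply Lemma \ref{L:chain} to the family $(\nu_\gamma)$ and the first
$L=j^d$ steps of the lattice path in the proof of Lemma \ref{L:snake}. With probability at least $e^{-CL}$, we have
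$Y_{[0,L]}\ge cL$ and $\max_{t\le L}|W(t)|\le CL^{1/d}$. By scaling, with probability at least $e^{-CL}$ we have
$Y\ge cL^{\eta/d}M^\alpha$ and $Y\ge cL^{\xi/2}$. Choose $L$ of order $u^{d/\eta}$ and $u^{2/\xi}$ respectively.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B89} K. Burdzy, Cut points on Brownian paths. \emph{Ann. Probab.} 17 (1989), 1012--1036.

\bibitem{CT62} Z. Ciesielski and S. J. Taylor, First passage times and sojourn times for Brownian motion in space and
the exact Hausdorff measure of the sample path. \emph{Trans. Amer. Math. Soc.} 103 (1962), 434--450.

\bibitem{GLPS} Y. Gao, X. Li, P. Panov and D. Shiraishi, Scaling limit of the occupation measure of random walk cut
points. arXiv:2310.09592.

\bibitem{HLLS} N. Holden, G. F. Lawler, X. Li and X. Sun, Minkowski content of Brownian cut points.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022). arXiv:1803.10613.

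\bibitem{KP} J.-P. Kahane and J. Peyri\`ere, Sur certaines martingales de Benoit Mandelbrot.
\emph{Adv. Math.} 22 (1976), 131--145.

\bibitem{K14} D. Kiss, Large deviation bounds for the volume of the largest cluster in 2D critical percolation.
\emph{Electron. Commun. Probab.} 19 (2014).

\bibitem{L96} G. F. Lawler, Hausdorff dimension of cut points for Brownian motion.
\emph{Electron. J. Probab.} 1 (1996), no.~2, 1--20.

\bibitem{L98} G. F. Lawler, Strict concavity of the intersection exponent for Brownian motion in two and three
dimensions. \emph{Math. Phys. Electron. J.} 4 (1998).

\bibitem{L05} G. F. Lawler, \emph{Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Values of Brownian intersection exponents II: Plane exponents.
\emph{Acta Math.} 187 (2001), 275--308.

\bibitem{LV} G. F. Lawler and B. Vermesi, Fast convergence to an invariant measure for non-intersecting
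3-dimensional Brownian paths. \emph{ALEA} 9 (2012). arXiv:1008.4830.

\bibitem{LX} C. Y. Lee and Y. Xiao, Local times of anisotropic Gaussian random fields and stochastic heat equation.
arXiv preprint, August 2023.

\bibitem{O26} OpenAI, An explicit exact Hausdorff gauge for SLE. Preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem{RZ} M. A. Rezaei and D. Zhan, Higher moments of the natural parameterization for SLE curves.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 182--199.

\bibitem{RT} C. A. Rogers and S. J. Taylor, Functions continuous and singular with respect to a Hausdorff measure.
\emph{Mathematika} 8 (1961), 1--31.

\bibitem{T64} S. J. Taylor, The exact Hausdorff measure of the sample path for planar Brownian motion.
\emph{Proc. Cambridge Philos. Soc.} 60 (1964), 253--258.

\bibitem{X97} Y. Xiao, H\"older conditions for the local times and the Hausdorff measure of the level sets of
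Gaussian random fields. \emph{Probab. Theory Related Fields} 109 (1997), 129--157.

\bibitem{Z26} D. Zhan, An exact Hausdorff measure as natural length for SLE. arXiv:2610.15066.

\end{thebibliography}

\end{document}
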